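# Determinant Maximization, Matroid Constraints and Non-Oblivious Local Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume spanned by a set of vectors is a standard measure of diversity in summarization, experimental design and network design. Given vectors in $\mathbb R^d$ and a matroid of rank $r$ on them, the task is to select a basis with the largest determinant. Let $k=\min\{r,d\}$. The optimal value can be estimated within a factor $e^{O(k)}$, but the best previous algorithms we know of that return a basis of a general matroid lose $k^{O(k)}$. We close this gap. We give deterministic polynomial-time algorithms with approximation ratio $40^r$ when $r\le d$ and $e^{12d}$ when $r\ge d$. In particular, D-optimal design has a constant-factor approximation under every matroid constraint. Unless P = NP, only the base of the exponential can be improved in general. Both algorithms use local search on a potential that deliberately gives too much weight to an entropy term.

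## 1 Introduction

Determinants are used to select diverse subsets in machine learning, statistics and combinatorial optimization. Each object is represented by a vector, and a set is scored by the squared volume that its vectors span. Long vectors raise the score and nearly parallel vectors lower it, so one number measures both quality and diversity. We study the problem of maximizing this score over the bases of a matroid of rank $r$.

Under a cardinality constraint, Nikolov [20] finds a solution within a factor $e^{r+o(r)}$ of the optimum. For general matroids, Anari, Oveis Gharan and Vinzant [3] estimate the optimal *value* within $e^{O(r)}$, but their argument does not produce a basis. Brown, Laddha, Pittu, Singh and Tetali [8] find a basis within $r^{O(r)}$. These results leave open whether a basis can be found with the same guarantee as the estimate. We show that it can, and deterministically.

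Our starting point is an idea that Borodin, Jain, Lee and Ye [6] use for a different diversity measure. Their objective is a submodular function plus a sum of distances. Their greedy algorithm is *non-oblivious*: it follows a potential in which the submodular term has half of its true weight. They treat matroids separately, by ordinary local search. For determinants, ordinary greedy selection and single-swap local search both have unbounded ratio (see the Appendix). The reweighting, however, does carry over.

The first part of the paper applies it to a continuous extension of the log-determinant. The extension has two terms, a concave function $g$ and a convex correction $-H$, where $H$ is an entropy. We run local search on $g-2H$, so $g$ has half of its natural relative weight. The factor 2 serves two purposes. It guarantees an improving direction unless the matroid forces a choice between exactly two elements. In that remaining case, it pays exactly for merging the two vectors into one and postponing the choice.

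This procedure loses too much when the fractional solution has large support. The second part of the paper therefore starts with an entropy weight close to 1 and raises it to 2 as the support shrinks. The result is a $40^r$-approximation.

Finally, we consider matroids whose rank exceeds the dimension $d$, as is usual in experimental design. The same local search gives a ratio of $e^{12d}$, regardless of the rank. The previous bound was $d^{O(d)}$ [7, 19].

Section 2 reviews earlier work, and Section 3 defines the problems. Section 4 introduces the potential, and Section 5 analyzes the local search. Sections 6 and 7 derive the two approximation ratios. Section 8 lists some remaining questions.

## 2 Related Work

Maximizing a principal minor amounts to finding the most likely outcome of a determinantal point process. Kulesza and Taskar [18] survey the use of these processes for diversification. Under a cardinality constraint, single-exponential ratios are due to Nikolov [20] for $r\le d$ and to Singh and Xie [22] for $r\ge d$.

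Nikolov and Singh [21] introduced a saddle-point relaxation that estimates the optimum under a partition matroid within $e^r$. Anari and Oveis Gharan [2] and Straszak and Vishnoi [23] extended this approach using real stable polynomials. Anari, Oveis Gharan and Vinzant [3] reached all matroids. Madan, Nikolov, Singh and Tantipongpipat [19] obtained an $e^{O(d)}$ estimate for $r\ge d$. Such estimates bound a sum over exponentially many sets. One route from the estimate to a good basis is therefore approximate counting or sampling of determinant-weighted bases. Our algorithm uses neither.

Among algorithms that return a solution, Ebrahimi, Straszak and Vishnoi [11] handle partition and regular matroids, with ratios that depend on the part sizes or the size of the ground set. Sun and Vondrák [24] recently obtained single-exponential ratios for partition matroids by a randomized method. The closest results for general matroids are the $r^{O(r)}$ ratio of [8], obtained through matroid intersection, and the $d^{O(d)}$ ratios of [7, 19].

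Several of our tools have precedents:

- Non-oblivious local search appears in Khanna et al. [17], and Filmus and Ward [14] apply it to matroids. Feldman [13] uses a weight that changes during the algorithm.
- Our function $g$ is the logarithm of a capacity in the sense of Gurvits [16]. Its combination with binary entropy appears in [2].
- Moving to smaller faces along convex directions is the principle of pipage rounding [1, 9]. Finding directions by intersecting subspaces is familiar from discrepancy algorithms such as [4].
- Replacing vectors by a random linear combination appears in Barvinok [5] and in [11], where multilinearity then recovers a single vector.

The new step is to show that one reweighted potential always allows either an improving move or a merge that costs nothing.

## 3 Problem Formulation

Let $U$ be a set of $n$ elements. Let $\mathcal M$ be a matroid on $U$ of rank $r\ge1$, given by an independence oracle. For a matrix $L$ indexed by $U$, we denote its principal submatrix on $S$ by $L_S$, with $\det L_\emptyset=1$.

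**Problem 1.** `Volume Maximization for Matroids`

Given a rational positive semidefinite matrix $L$, find a set $S\subseteq U$ that
$$\text{maximizes }\ \det L_S\qquad\text{subject to }\ S\text{ being a basis of }\mathcal M.$$

If $L$ is the Gram matrix of vectors $v_i$, the objective is the squared volume spanned by the selected vectors. It vanishes when $r$ exceeds the dimension, and the following objective is used in its place.

**Problem 2.** `D-Optimal Design for Matroids`

Given vectors $v_i\in\mathbb Q^d$ for $i\in U$, where $d\le r$, find a set $S\subseteq U$ that
$$\text{maximizes }\ \det\Big(\sum_{i\in S}v_iv_i^{\mathsf T}\Big)\qquad\text{subject to }\ S\text{ being a basis of }\mathcal M.$$

The two problems agree when $r=d$. In that case there is a constant $c>1$ for which a $c^d$-approximation is NP-hard, even for a uniform matroid [10]. We write OPT for the optimal value.

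Let $P$ be the convex hull of the indicator vectors $\mathbf 1_S$ of the bases. For $x\in P$, let $Q(x)$ be the smallest face of $P$ containing $x$. Every face is itself the base polytope of a matroid. Splitting that matroid into connected components gives the following known description [12, Section 2].

**Lemma 1.** *For each $x\in P$ there is a partition of $U$ such that $Q(x)=\prod_C Q_C$, the product being over the parts. Each $Q_C\subseteq\mathbb R^C$ is a 0/1 polytope of dimension $|C|-1$ on which the sum of the coordinates is a fixed integer.*

We call the parts of size at least two the *blocks* of $x$. Since $x$ is in the relative interior of $Q(x)$, the blocks partition its fractional coordinates. The directions within $Q(x)$ are the vectors on these coordinates that sum to zero on every block. The sum of $x$ over a block is a positive integer, so there are at most $r$ blocks.

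One can optimize linear functions over $P$ in polynomial time. Hence one can also compute the blocks, find the longest feasible step in a given direction, and write $x$ as a convex combination of at most $n$ vertices of $Q(x)$ [15, Chapter 6]. Rounding the coefficients of this combination to multiples of $1/N$, with sum one, moves each coordinate by at most $n/N$ and stays in $Q(x)$. We call this operation *tidying*, and use it to keep the numbers short.

## 4 Entropy and the Potential Function

In this section and the next, $L$ is Hermitian and positive definite, with rational real and imaginary parts. Complex entries arise when we merge vectors. Put $w(T)=\det L_T$. Fix $B\ge1$, polynomial in the encoding length of $L$, such that all eigenvalues of $L$ lie in $[e^{-B/n},e^{B/n}]$. Then $|\ln w(T)|\le B$ for all $T$.

For $y\in\mathbb R_{>0}^U$ and $x\in[0,1]^U$, define
$$Z(y)=\sum_{T\subseteq U}w(T)\prod_{i\in T}y_i=\det(I+\operatorname{diag}(y)L),$$
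$$g_L(x)=\inf_{y>0}\Big[\ln Z(y)-\sum_i x_i\ln y_i\Big].$$
Let $\nu_y$ be the distribution that gives $T$ probability $w(T)\prod_{i\in T}y_i/Z(y)$. The *marginals* of a distribution on sets are the numbers $\Pr[i\in T]$. Standard entropy duality [25, Chapter 3], valid for arbitrary positive weights $w$, states that
$$g_L(x)=\max\Big\{\sum_T\nu(T)\ln\frac{w(T)}{\nu(T)}\ :\ \nu\text{ has marginals }x\Big\}.\tag{1}$$
For $x$ in the open cube, the maximizer is the unique $\nu_y$ with marginals $x$. Moreover, $\nabla^2g_L(x)=-\Gamma^{-1}$, where $\Gamma\succ0$ is the covariance matrix of $\mathbf 1_T$ under $\nu_y$. By (1), we have $g_L(\mathbf 1_S)=\ln w(S)$ and $|g_L|\le B+n$.

Let $h(a)=-a\ln a-(1-a)\ln(1-a)$ and $H(x)=\sum_i h(x_i)$. We will use the inequality
$$-(1-a)\ln(1-a)\le a.\tag{2}$$
It gives $h(a)\le a\ln(e/a)$, and the right side is concave and increasing on $[0,1]$. So if $x$ has at most $j$ fractional coordinates, and their sum is at most $s\le j$, then
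$$H(x)\le s\ln(ej/s).\tag{3}$$

**Lemma 2.**

*(a) If $\|x-x'\|_\infty\le\delta\le\frac12$, then $|g_L(x)-g_L(x')|\le 2Bn\delta+nh(\delta)$.*

*(b) Suppose $x$ is integral outside $J$, and let $A=\{i\notin J:x_i=1\}$. Then $g_L(x)=\ln w(A)+g_{L'}(x|_J)$, where $L'$ is the Schur complement of $L_A$ in $L_{A\cup J}$.*

*(c) In time polynomial in the input length and $\log(1/\zeta)$, one can compute $g_L(x)$ within $\zeta$, together with a rational $y$ for which every marginal of $\nu_y$ is within $\zeta$ of the corresponding coordinate of $x$.*

*Proof.* (a) Draw $T$ from the maximizer in (1). Randomly add or remove each element $i$, with overall probability $|x_i-x'_i|$, to obtain a set $T'$ with marginals $x'$. The expectation of $\ln w$ changes by at most $2Bn\delta$. Since $T'$ and $T\triangle T'$ determine $T$, the entropy falls by at most $nh(\delta)$. Apply (1), and then exchange the roles of $x$ and $x'$.

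(b) This follows from (1) and the identity $w(A\cup T)=w(A)\det L'_T$.

(c) By (a), we may first move $x$ into $[\delta,1-\delta]^U$, with $\ln(1/\delta)$ polynomially bounded. The function $f(z)=\ln Z(e^z)-\langle z,x\rangle$ is convex. Its gradient is the marginal vector of $\nu_{e^z}$ minus $x$, and its Hessian is at most $nI$. At its minimizer, the odds $x_i/(1-x_i)$ are within a factor $e^{2B}$ of $e^{z_i}$. Hence $|z_i|\le2B+\ln(1/\delta)$, and the ellipsoid method minimizes $f$ over this box to the required accuracy. The bound $\|\nabla f\|_2^2\le2n(f-\min f)$ gives the claim about marginals. ∎

The next lemma supplies the improving directions. It says that the correlation matrix of $\nu_y$ has many large eigenvalues.

**Lemma 3.** *Let $\nu_y$ have marginals $x$ and covariance matrix $\Gamma$. Put $X=\operatorname{diag}(x_i)$, $D=\operatorname{diag}(x_i(1-x_i))$ and $s=\sum_i x_i$. Then $\Gamma\preceq X$, and the off-diagonal entries of $\Gamma$ are nonpositive. For $0\le m<n$, the eigenvalues $\mu_1\ge\dots\ge\mu_n$ of $D^{-1/2}\Gamma D^{-1/2}$ satisfy*
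$$\mu_{m+1}\ge1-\frac{\min\{m,s\}}{n-m}.$$

*Proof.* Put $L_y=\operatorname{diag}(y)^{1/2}L\operatorname{diag}(y)^{1/2}$ and $K=L_y(I+L_y)^{-1}$. Then $0\preceq K\preceq I$, and the standard identity for determinantal processes [18] gives $\Pr[A\subseteq T]=\det K_A$. Thus $K_{ii}=x_i$ and $\Gamma=X-R$, where $R_{ik}=|K_{ik}|^2$. The matrix $R$ is positive semidefinite by the Schur product theorem. This proves the first two claims.

Since $K^2\preceq K$, we have $\sum_{k\ne i}|K_{ik}|^2\le x_i(1-x_i)$. So $2D-\Gamma$ is diagonally dominant, and $\mu_1\le2$. The eigenvalues sum to $n$, whence $n\le2m+(n-m)\mu_{m+1}$. This is the bound with $m$ in the numerator.

For the other bound we may assume $s<n-m$. The matrix $X^{-1/2}RX^{-1/2}$ is positive semidefinite with trace $s$. Its $m+1$ smallest eigenvalues are therefore at most $s/(n-m)$. On a subspace of dimension $m+1$ we obtain
$$\xi^{\mathsf T}\Gamma\xi\ge\Big(1-\frac s{n-m}\Big)\xi^{\mathsf T}X\xi\ge\Big(1-\frac s{n-m}\Big)\xi^{\mathsf T}D\xi.$$
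The Courant–Fischer theorem finishes the proof. ∎

**Corollary 1.** *The function $F(x)=g_L(x)+\sum_i x_i\ln x_i$ is concave on $[0,1]^U$, and $F(\mathbf 1_S)=\ln\det L_S$.*

*Proof.* In the open cube its Hessian is $X^{-1}-\Gamma^{-1}\preceq0$. Concavity extends to the boundary by Lemma 2(a). The value at $\mathbf 1_S$ follows from (1). ∎

We can now define the potential. It has a weight $\lambda$ and a vector of *rates* $\rho\in(0,1]^U$. With $\alpha_i=\rho_ix_i$, let
$$H_\rho(x)=H(\alpha)+\sum_i\alpha_i\ln\rho_i=\sum_i\big[-\alpha_i\ln x_i-(1-\alpha_i)\ln(1-\alpha_i)\big],\tag{4}$$
$$\Phi_\lambda(x)=g_L(\alpha)-\lambda H_\rho(x).$$
The $i$th term of the last sum in (4) lies between $0$ and $h(\alpha_i)$. Until Section 7 we need only the case where all rates equal 1, and then $\Phi_\lambda=g_L-\lambda H$.

## 5 Faces and Local Search

This section shows how to round any point of the base polytope with almost no loss in $g_L-2H$.

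**Theorem 1.** *Given a rational $x\in P$ and $\varepsilon>0$, a deterministic algorithm finds a basis $S$ with*
$$\ln\det L_S\ge g_L(x)-2H(x)-\varepsilon.$$
*Its running time is polynomial in the input length and $1/\varepsilon$.*

We first describe the merge. View $L$ as the Gram matrix of linearly independent vectors $v_i$. Suppose $\{a,b\}$ is a block, with $p=x_a\ge q=x_b$, so that $p+q=1$. For a complex number $\omega$ of modulus one, let $L^\omega$ be the Gram matrix obtained by replacing $v_a$ with
$$pv_a+\omega qv_b.$$
This matrix is positive definite and can be computed directly from $L$. To *merge* the block, we replace $L$ by $L^\omega$ and set $(x_a,x_b)=(1,0)$. By Lemma 1, the new point lies in a proper face of $Q(x)$.

**Rounding Algorithm**

```
while x is fractional
    if x has a block of size two
        merge it, choosing ω by Lemma 5
    else
        move x to a smaller face by local search on g − 2H (Lemma 4)
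end while
let S be the basis with indicator vector x
for each merged block {a,b}, from last to first
    restore the matrix L that preceded this merge
    replace S by the better of S and S − a + b
return S
```

The proof rests on two lemmas, one for each branch of the loop. We state the first in the generality needed later.

**Lemma 4.** *Let $x\in P$ have a set $J$ of $j>0$ fractional coordinates, and suppose $\rho_i=1$ whenever $x_i=1$. Put $s=\sum_{i\in J}\rho_ix_i$. Let $W\subseteq\mathbb R^J$ be a subspace of codimension $m<j$ whose vectors sum to zero on every block. Let $1\le\lambda\le2$ and $0<\eta<1$, with all data rational. Assume one of the following:*

*(a) $1/\lambda\le1-m/(j-m)$;*

*(b) $1/\lambda\le1-s/(j-m)$, and $W$ is orthogonal to $\rho|_J$.*

*Then one can compute a point $x'$ in a proper face of $Q(x)$ with $\Phi_\lambda(x')\ge\Phi_\lambda(x)-\eta$. In case (b), also $\sum_{i\in J}\rho_ix'_i\le s+\eta$. The time is polynomial in the input length, $1/\eta$ and $1/\min_i\rho_i$.*

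*Proof.* Put $\gamma=\eta/(2n)$, $\lambda'=\lambda+\gamma$ and $\Psi=\Phi_{\lambda'}$. Since $0\le H_\rho\le n$, it suffices to lose at most $\eta/2$ in $\Psi$. The vector $\alpha$ is integral outside $J$ and will not change there. By Lemma 2(b), we may discard those coordinates. Write $Q$ for the initial face. Using the first expression in (4), we also regard $\Psi$ as a function of $\alpha$ on the whole cube.

In this proof, *polynomial* refers to $n$, $B$, $1/\eta$ and $1/\min_i\rho_i$. By Lemma 2(a), there is an inverse polynomial $\delta\le\eta/(4n)$ such that moving each coordinate by at most $\delta$ changes $\Psi$ by at most $\eta/4$. Set
$$\sigma=\frac{\delta\min_i\rho_i}{2},\qquad t_0=\frac{\gamma\sigma^3}{240n^2},\qquad \Delta=\frac{\gamma\sigma t_0^2}{80n}.$$
A precision $\zeta\le\sigma$ will be fixed at the end. We repeat the following step until $x$ reaches a proper face of $Q$. After every step we tidy $x$, moving each coordinate by at most $\zeta$.

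*A nearly integral coordinate.* Suppose some $x_i$ is within $\delta$ of 0 or 1. Write $x$ as a convex combination of vertices of $Q$. Drop the vertices whose $i$th coordinate differs from that integer, and renormalize. Every coordinate moves by at most $\delta$, and we reach a proper face.

*Choosing a direction.* Otherwise, $\alpha\in[2\sigma,1-2\sigma]^J$. By Lemma 2(c), compute a rational $y$ such that the marginals $\tilde\alpha$ of $\nu_y$ are within $\zeta$ of $\alpha$. Let $\Gamma$ and $D$ be as in Lemma 3 for this distribution. Both are rational and can be computed exactly.

Lemma 3, applied on $J$, gives
$$\mu_{m+1}\ge\frac1\lambda-\frac{\gamma}{100}.$$
In case (b) this uses $\sum_i\tilde\alpha_i\le s+\gamma/100$, which our choice of $\zeta$ will ensure. Hence $\mu_k\ge1/3$ and $\lambda'\mu_k\ge1+\gamma/3$ for all $k\le m+1$.

Consider the quadratic form
$$\Theta(\xi)=\lambda'(\Gamma\xi)^{\mathsf T}D^{-1}(\Gamma\xi)-\xi^{\mathsf T}\Gamma\xi.$$
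Take a $D$-orthonormal basis of vectors satisfying $\Gamma\xi_k=\mu_kD\xi_k$. In this basis $\Theta$ is diagonal, with entries $\mu_k(\lambda'\mu_k-1)$. Therefore $\Theta(\xi)\ge(\gamma/9)\,\xi^{\mathsf T}D\xi$ on a subspace of dimension $m+1$.

The condition $((\Gamma\xi)_i/\rho_i)_{i\in J}\in W$ defines a rational subspace of codimension $m$. The two subspaces share a nonzero vector. So the form $\Theta(\xi)-(\gamma/10)\,\xi^{\mathsf T}D\xi$ takes a positive value on the second subspace, and symmetric Gaussian elimination finds a rational $\xi$ at which it does. Normalize so that $\|\xi\|_1=1$, and put $u=\Gamma\xi$. Since $D\succeq(\sigma/2)I$, we have
$$\Theta(\xi)\ge\frac{\gamma\sigma}{20n},\qquad\|u\|_\infty\le1.\tag{5}$$

*The gain along this direction.* Let $\varphi(T)=\langle\xi,\mathbf 1_T-\tilde\alpha\rangle$. Under $\nu_y$ it has mean zero and variance $\xi^{\mathsf T}\Gamma\xi$, and $|\varphi|\le1$. For $|t|\le\frac12$, the function $\nu_y(T)(1+t\varphi(T))$ is a probability distribution with marginals $\tilde\alpha+tu$. Substituting it in (1) gives
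$$\begin{aligned}g_L(\tilde\alpha+tu)&\ge g_L(\tilde\alpha)-t\langle\ln y,u\rangle-\mathbb E_{\nu_y}[(1+t\varphi)\ln(1+t\varphi)]\\&\ge g_L(\tilde\alpha)-t\langle\ln y,u\rangle-\tfrac12t^2\,\xi^{\mathsf T}\Gamma\xi-|t|^3.\end{aligned}$$
The second line uses $(1+a)\ln(1+a)\le a+a^2/2+|a|^3$ for $|a|\le\frac12$.

The Hessian of $H$ at $\tilde\alpha$ is $-D^{-1}$, and $|h'''|\le4/\sigma^2$ on $[\sigma/2,1-\sigma/2]$. For $|t|\le t_0$, Taylor's theorem and (5) now give
$$\begin{aligned}\Psi(\tilde\alpha+tu)-\Psi(\tilde\alpha)&\ge ct+\tfrac12t^2\Theta(\xi)-3n|t|^3/\sigma^2\\&\ge ct+\Delta(t/t_0)^2,\end{aligned}\tag{6}$$
where $c=-\langle\ln y+\lambda'\nabla H(\tilde\alpha)+\lambda'\ln\rho,\,u\rangle$. Compute $c$ approximately, and negate $\xi$ if necessary, so that $c\ge-\zeta$.

Move each $x_i$ to $x_i+tu_i/\rho_i$, using the largest $t\in[0,t_0]$ that stays in $Q$. The direction belongs to $W$, so either $t=t_0$ or we reach a proper face.

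*Termination.* The actual gain falls short of $\Delta(t/t_0)^2$ only through the error in $c$, the replacement of $\alpha$ by $\tilde\alpha$, and tidying. By Lemma 2(a), an inverse polynomial $\zeta$ makes these errors total at most $\min\{\Delta/2,\eta/4\}$ per step. Every step except the last then gains at least $\Delta/2$. Since $\Psi$ is polynomially bounded, the number of steps has a polynomial bound $N$ that does not depend on $\zeta$. The last step loses at most $\eta/2$.

Finally, require $(N+1)n\zeta\le\gamma/100$. In case (b), moves within $W$ preserve $\sum_{i\in J}\rho_ix_i$. This justifies the bound on $\sum_i\tilde\alpha_i$ used above. The final sum is at most $s+\gamma/100+n\delta\le s+\eta$. ∎

A merge lowers $H$ by $2h(p)$. The next lemma shows that it lowers $g$ by at most twice that amount, up to the chosen precision.

**Lemma 5.** *Let $x'$ be the point obtained by merging the block $\{a,b\}$.*

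*(a) For every $\omega$ and every $T\subseteq U\setminus\{a,b\}$,*
$$\det L^\omega_{T+a}\le\max\{w(T+a),w(T+b)\}.$$

*(b) In time polynomial in the input length and $1/\eta$, one can find $\omega$, with rational real and imaginary parts, such that*
$$g_{L^\omega}(x')\ge g_L(x)-4h(p)-\eta.$$

*Proof.* Let $v_a^\perp$ and $v_b^\perp$ be the components of $v_a$ and $v_b$ orthogonal to the vectors of $T$. Then $w(T+a)=w(T)\|v_a^\perp\|^2$, and likewise for $b$. Also
$$w_\omega(T):=\det L^\omega_{T+a}=w(T)\,\|pv_a^\perp+\omega qv_b^\perp\|^2.\tag{7}$$
Part (a) follows from the triangle inequality and $p+q=1$.

For (b), first let $\omega$ be uniform on the unit circle. For any vectors $v\ne0$ and $v'$, we have $\mathbb E\ln\|v+\omega v'\|\ge\ln\|v\|$. To see this, project onto the line through $v$ and use Jensen's formula, $\mathbb E\ln|z+\omega z'|=\ln\max\{|z|,|z'|\}$. Applying the inequality to (7) with the two vectors in either order gives
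$$\mathbb E\ln w_\omega(T)\ge\ln\max\{p^2w(T+a),\,q^2w(T+b)\}\ge\ln\bar w(T),\tag{8}$$
where $\bar w(T)=p^3w(T+a)+q^3w(T+b)$.

Next we compare $\bar w$ with $w$. Fix positive values of $y$ outside $\{a,b\}$, and write
$$Z=Z_0+y_aZ_a+y_bZ_b+y_ay_bZ_{ab}.$$
The covariance of $a$ and $b$ is nonpositive by Lemma 3, which means that $Z_0Z_{ab}\le Z_aZ_b$. Hence $Z\le(Z_0+y_aZ_a)(Z_0+y_bZ_b)/Z_0$. Choose $y_a=pZ_0/(qZ_a)$ and $y_b=qZ_0/(pZ_b)$. Then
$$\frac{Z}{y_a^py_b^q}\le e^{2h(p)}Z_a^pZ_b^q=e^{4h(p)}(p^2Z_a)^p(q^2Z_b)^q\le e^{4h(p)}(p^3Z_a+q^3Z_b),$$
where the last step is the weighted AM–GM inequality.

The polynomial $p^3Z_a+q^3Z_b$ has coefficients $\bar w(T)$. Divide by $\prod_{i\ne a,b}y_i^{x_i}$, take logarithms and the infimum, and apply (1) to the weights $\bar w$. We obtain a distribution $\nu$ on subsets of $U\setminus\{a,b\}$, with marginals $x_i$, such that
$$\sum_T\nu(T)\ln\frac{\bar w(T)}{\nu(T)}\ge g_L(x)-4h(p).$$
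This distribution does not depend on $\omega$. Define $\psi(\omega)=\sum_T\nu(T)\ln(w_\omega(T)/\nu(T))$. By (1), $g_{L^\omega}(x')\ge\psi(\omega)$. By (8), the mean of $\psi$ is at least $g_L(x)-4h(p)$.

It remains to choose $\omega$ deterministically. Fischer's inequality gives
$$p^2w(T+a+b)=\det L^\omega_{T+a+b}\le w_\omega(T)\,w(\{b\}).$$
Together with (a) and $p\ge\frac12$, this shows that $e^{-2B}/4\le w_\omega(T)\le e^B$. By (7), $w_\omega(T)$ is a constant plus a sinusoid in the argument of $\omega$. Its logarithm therefore has total variation at most $6B+4$ around the circle, and so does $\psi$.

Choose polynomially many rational points that cut the circle into arcs of normalized length at most $\eta/(12B+8)$. At one of them, $\psi$ is at least its mean minus $\eta/2$. Evaluate $g_{L^\omega}(x')$ within $\eta/4$ at every chosen point, and take the best. ∎

*Proof of Theorem 1.* We may assume $\varepsilon<1$. Take all rates equal to 1 and $\eta=\varepsilon/n$.

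If there is a block of size two, Lemma 5(b) shows that merging it lowers $g_L-2H$ by at most $\eta$. Otherwise, the $j$ fractional coordinates form $m\le j/3$ blocks. Let $W$ be the space of all directions within $Q(x)$. Since $1-m/(j-m)\ge\frac12$, Lemma 4(a) applies with $\lambda=2$, and again the loss is at most $\eta$.

Each iteration lowers the dimension of $Q(x)$, so there are at most $n$ iterations. At the end $x=\mathbf 1_S$, and the potential equals $\ln\det L_S$ for the current matrix.

Now undo the merges in reverse order. The faces visited are nested. By induction, when we undo the merge of $\{a,b\}$, the set $S$ is a vertex of the face reached by that merge. In particular, it contains $a$ and not $b$. By Lemma 1, both $S$ and $S-a+b$ are vertices of the face that preceded the merge. By Lemma 5(a), one of them has at least the current determinant under the restored matrix. This proves the guarantee.

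Finally, the numbers stay short. The merged pairs are disjoint, and each merge applies a $2\times2$ matrix with singular values in $[1/\sqrt8,\sqrt2]$. The bounds on the eigenvalues of $L$ therefore worsen by a factor of at most 8 in total, so one polynomial value of $B$ serves throughout. The outputs of Lemma 4 are tidied, so their denominators are polynomial in $n$, $B$ and $1/\eta$. Every entry of the current matrix combines at most four original entries, with coefficients of polynomial length. ∎

## 6 Volume Maximization

Theorem 1 does not yet give a single-exponential ratio, because $H(x)$ can be of order $r\ln(n/r)$. However, a point with large support has few blocks compared with its number of fractional coordinates. Lemma 4 then allows a weight close to 1.

**Theorem 2.** *Problem 1 has a deterministic polynomial-time $40^r$-approximation for every matroid of rank $r$.*

All rates equal 1 in this section. Define $\lambda(\tau)=1+1/(\tau-2)$ for $\tau\ge3$, and $\lambda(\infty)=1$.

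**Volume Algorithm**

```
let x approximately maximize F over P
while x has j > 3r fractional coordinates
    move x to a smaller face by local search with weight λ(j/r)
end while
apply the Rounding Algorithm to x
```

*Proof.* First assume that $L$ is positive definite. By Corollary 1 and Lemma 2, the ellipsoid method [15] finds $x^0\in P$ with $F(x^0)\ge\ln\mathrm{OPT}-\eta$. By (2),
$$\Phi_1(x^0)\ge F(x^0)-r.$$

In each iteration, let $W$ be the space of all directions within $Q(x)$. Its codimension $m$ is the number of blocks, so $m\le r$. Hence
$$1-\frac m{j-m}\ge\frac{j-2r}{j-r}=\frac1{\lambda(j/r)},$$
and Lemma 4(a) applies.

Let $x^0,\dots,x^k$ be the successive points, where $k\le n$. Let $j_i$ be the number of fractional coordinates of $x^i$. Put $\tau_i=\max\{j_i/r,3\}$ and $\tau_{-1}=\infty$. This sequence is nonincreasing and ends at $\tau_k=3$, where the weight is 2.

By (3), $H(x^i)\le r\ln(e\tau_i)$. Raising the weight at $x^i$ therefore lowers the potential by
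$$\big(\lambda(\tau_i)-\lambda(\tau_{i-1})\big)H(x^i)\le r\int_{\tau_i}^{\tau_{i-1}}\frac{\ln(e\tau)}{(\tau-2)^2}\,d\tau.$$
These losses total at most
$$r\int_3^\infty\frac{\ln(e\tau)}{(\tau-2)^2}\,d\tau=r\Big(1+\frac32\ln3\Big).$$
Each local search loses at most $\eta$. Take $\eta=1/(100(n+2))$ and apply Theorem 1 to $x^k$ with $\varepsilon=\eta$. Since $e^2\,3^{3/2}<38.4$, we obtain
$$\ln\det L_S\ge\ln\mathrm{OPT}-r\Big(2+\frac32\ln3\Big)-\frac1{100}\ge\ln\mathrm{OPT}-r\ln39.$$

For semidefinite $L$, scale the entries to integers. If $\mathrm{OPT}=0$, every basis is optimal, so assume $\mathrm{OPT}\ge1$. Choose a rational $\theta>0$ of polynomial length such that $\det(L+\theta I)_T\le\det L_T+40^{-r}/100$ for all $T$. Running the algorithm on $L+\theta I$ gives
$$\det L_S\ge39^{-r}\,\mathrm{OPT}-40^{-r}/100\ge40^{-r}\,\mathrm{OPT}.\qquad∎$$

## 7 Experimental Design

When $r$ is much larger than $d$, we want the loss to depend on $d$ alone. By the Cauchy–Binet formula, the objective of Problem 2 is a sum over the $d$-element subsets of $S$. We therefore keep two vectors. The vector $x$ describes the basis, while $\alpha\le x$ describes a random $d$-element subset of it. The rates record the ratio between them.

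**Theorem 3.** *Problem 2 has a deterministic polynomial-time $e^{12d}$-approximation for every matroid.*

We need one further lemma, which lets us raise $\alpha_i$ to $x_i$.

**Lemma 6.** *Let $L'$ be obtained from $L$ by adding 1 to $L_{ii}$. Let $\alpha'$ be obtained from $\alpha\in[0,1]^U$ by replacing $\alpha_i$ with any value in $[\alpha_i,1]$. Then $g_{L'}(\alpha')\ge g_L(\alpha)$.*

*Proof.* For $T\ni i$ we have $\det L'_T=w(T)+w(T-i)$. So the polynomial of $L'$ is $Z'(y)=(1+y_i)Z(\hat y)$, where $\hat y$ is $y$ with $y_i$ replaced by $y_i/(1+y_i)$. By the definition of $g_L$,
$$Z'(y)\ge e^{g_L(\alpha)}(1+y_i)^{1-\alpha_i}\prod_k y_k^{\alpha_k}\ge e^{g_L(\alpha)}\prod_k y_k^{\alpha'_k}.$$
The last step uses $0\le\alpha'_i-\alpha_i\le1-\alpha_i$. ∎

To *release* an element $i$, we add 1 to $L_{ii}$ and set $\rho_i=1$. By Lemma 6, this does not lower $g_L(\alpha)$. If $x_i=1$, it also makes the $i$th term of (4) zero, so it does not lower $\Phi_\lambda$.

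*Proof of Theorem 3.* Scale the vectors to integers. As before, we may assume $\mathrm{OPT}\ge1$. Let $G$ be their Gram matrix, and put $A_S=\sum_{i\in S}v_iv_i^{\mathsf T}$. Choose a positive integer $\kappa$ of polynomial length such that
$$\det(A_S+I/\kappa)\le\det A_S+e^{-12d}/10\qquad\text{for all }S.\tag{9}$$
Start with $L=L^0=\kappa G+I/(10n)$. For every set $S$,
$$\det(I+L^0)_S\le e^{0.1}\det(I+\kappa G_S)=e^{0.1}\kappa^d\det(A_S+I/\kappa).\tag{10}$$

*The relaxation.* Maximize
$$g_L(\alpha)+\sum_i\alpha_i\ln x_i=F(\alpha)-\sum_i\alpha_i\ln\frac{\alpha_i}{x_i}\tag{11}$$
subject to $x\in P$, $0\le\alpha\le x$ and $\sum_i\alpha_i\le d$. Terms with $\alpha_i=0$ are zero. The function is continuous on this domain. It is concave by Corollary 1 and the joint convexity of relative entropy, so we can maximize it within $0.01$.

Its maximum is at least $\ln(\kappa^d\,\mathrm{OPT})$. Indeed, let $O$ be an optimal basis. By Cauchy–Binet, $\nu(T)=\det G_T/\mathrm{OPT}$ is a distribution on the $d$-element subsets of $O$. Take $x=\mathbf 1_O$, let $\alpha$ be the marginals of $\nu$, and use (1) with $w(T)\ge\kappa^d\det G_T$.

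From the computed solution, define
$$\rho_i=(1-2n\delta)\frac{\alpha_i}{x_i}+\delta,$$
reading $0/0$ as 0, and reset $\alpha_i=\rho_ix_i$. Each $\alpha_i$ changes by at most $2n\delta x_i$. By Lemma 2(a), a small enough inverse polynomial $\delta$ changes (11) by at most $0.01$. Now $\delta\le\rho_i\le1$ and $\sum_i\alpha_i\le d-n\delta$. By (2) and (4),
$$\Phi_1(x)\ge\ln(\kappa^d\,\mathrm{OPT})-d-0.02.$$

*Reducing the support.* Release every element with $x_i=1$. While $x$ has $j\ge4d+2$ fractional coordinates, put
$$\tau=\frac{j-2}{2d}\ge2,\qquad\lambda=1+\frac1{\tau-1}.$$
Apply Lemma 4(b) with $\eta=\min\{\delta,1/(100n)\}$, taking for $W$ the directions within $Q(x)$ that are orthogonal to $\rho$. Then release the elements whose coordinates have just become 1.

We check the hypothesis of the lemma. There are at most $n$ calls, and each raises the sum $s$ by at most $\delta$. Hence $s\le d$ throughout. There are at most $j/2$ blocks, so $m\le j/2+1$. Thus $1-s/(j-m)\ge1-1/\tau=1/\lambda$, as required.

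Before each call, (3) and $j=2d\tau+2\le3d\tau$ give $H_\rho(x)\le H(\alpha)\le d\ln(3e\tau)$. As in the proof of Theorem 2, the increases in the weight cost at most
$$d\int_2^\infty\frac{\ln(3e\tau)}{(\tau-1)^2}\,d\tau=d(1+\ln12).$$
The calls themselves lose at most $0.01$ in total. Since $H_\rho\ge0$, the loop ends with
$$g_L(\alpha)\ge\ln(\kappa^d\,\mathrm{OPT})-d(2+\ln12)-0.03.$$

*Rounding.* Release all elements that have not yet been released. The matrix becomes $I+L^0$ and $\alpha$ becomes $x$, so the same lower bound holds for $g_{I+L^0}(x)$. At most $4d+1\le5d$ coordinates are fractional, and hence $2H(x)\le10d\ln2$.

Apply Theorem 1 with $\varepsilon=0.01$. Since $2+\ln12+10\ln2<11.42$, it returns a basis with
$$\det(I+L^0)_S\ge e^{-11.5d}\kappa^d\,\mathrm{OPT}.$$
By (9) and (10),
$$\det A_S\ge e^{-11.6d}\,\mathrm{OPT}-e^{-12d}/10\ge e^{-12d}\,\mathrm{OPT}.\qquad∎$$

The D-optimality criterion is usually normalized as $(\det A_S)^{1/d}$. Taking $d$th roots gives the following.

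**Corollary 2.** *Normalized D-optimal design has a deterministic polynomial-time constant-factor approximation under every matroid constraint.*

## 8 Conclusion

For determinant maximization over any matroid, a basis can be found deterministically with a single-exponential guarantee. This matches the known estimation bounds, and the hardness bound, up to the base of the exponential. The method is to search on a reweighted objective and to increase the distortion only as the support shrinks.

We have not optimized the constants. Can the base 40 be lowered to $e$, the value known for a cardinality constraint? The running time is a large polynomial, and we have not implemented the algorithm. A version that works directly with exchanges between bases would be more practical. Finally, the merge relies on taking linear combinations of vectors. It would be interesting to find a substitute that works for the coefficients of an arbitrary real stable polynomial.

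## References

[1] A. Ageev and M. Sviridenko. Pipage rounding: a new method of constructing algorithms with proven performance guarantee. *J. Comb. Optim.*, 2004.

[2] N. Anari and S. Oveis Gharan. A generalization of permanent inequalities and applications in counting and optimization. *STOC*, 2017.

[3] N. Anari, S. Oveis Gharan and C. Vinzant. Log-concave polynomials, entropy, and a deterministic approximation algorithm for counting bases of matroids. *FOCS*, 2018.

[4] N. Bansal, A. Laddha and S. Vempala. A unified approach to discrepancy minimization. *APPROX/RANDOM*, 2022.

[5] A. Barvinok. Polynomial time algorithms to approximate permanents and mixed discriminants within a simply exponential factor. *Random Struct. Algorithms*, 1999.

[6] A. Borodin, A. Jain, H. C. Lee and Y. Ye. Max-sum diversification, monotone submodular functions and dynamic updates. arXiv:1203.6397; *ACM Trans. Algorithms*, 2017.

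[7] A. Brown, A. Laddha, M. Pittu and M. Singh. Efficient determinant maximization for all matroids. Preprint, 2022.

[8] A. Brown, A. Laddha, M. Pittu, M. Singh and P. Tetali. Determinant maximization via matroid intersection algorithms. *FOCS*, 2022.

[9] G. Calinescu, C. Chekuri, M. Pál and J. Vondrák. Maximizing a monotone submodular function subject to a matroid constraint. *SIAM J. Comput.*, 2011.

[10] M. Di Summa, F. Eisenbrand, Y. Faenza and C. Moldenhauer. On largest volume simplices and sub-determinants. *SODA*, 2015.

[11] J. Ebrahimi, D. Straszak and N. Vishnoi. Subdeterminant maximization via nonconvex relaxations and anti-concentration. *FOCS*, 2017.

[12] E. M. Feichtner and B. Sturmfels. Matroid polytopes, nested sets and Bergman fans. *Port. Math.*, 2005.

[13] M. Feldman. Guess free maximization of submodular and linear sums. *Algorithmica*, 2021.

[14] Y. Filmus and J. Ward. Monotone submodular maximization over a matroid via non-oblivious local search. *SIAM J. Comput.*, 2014.

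[15] M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.

[16] L. Gurvits. Van der Waerden/Schrijver–Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all. *Electron. J. Combin.*, 2008.

[17] S. Khanna, R. Motwani, M. Sudan and U. Vazirani. On syntactic versus computational views of approximability. *SIAM J. Comput.*, 1998.

[18] A. Kulesza and B. Taskar. Determinantal point processes for machine learning. *Found. Trends Mach. Learn.*, 2012.

[19] V. Madan, A. Nikolov, M. Singh and U. Tantipongpipat. Maximizing determinants under matroid constraints. *FOCS*, 2020.

[20] A. Nikolov. Randomized rounding for the largest simplex problem. *STOC*, 2015.

[21] A. Nikolov and M. Singh. Maximizing determinants under partition constraints. *STOC*, 2016.

[22] M. Singh and W. Xie. Approximate positive correlated distributions and approximation algorithms for D-optimal design. *SODA*, 2018.

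[23] D. Straszak and N. Vishnoi. Real stable polynomials and matroids: optimization and counting. *STOC*, 2017.

[24] Y. Sun and J. Vondrák. Determinant maximization subject to a partition matroid constraint via stable distributions. Preprint, 2026. Cited from memory; no proof here depends on it.

[25] M. Wainwright and M. Jordan. Graphical models, exponential families, and variational inference. *Found. Trends Mach. Learn.*, 2008.

## Appendix: Greedy Selection and Single Swaps Applied to Determinants

Both methods can fail already at rank two. Take the partition matroid that selects one element from $\{a_1,b_1\}$ and one from $\{a_2,b_2\}$. For small $\varepsilon>0$, let
$$v_{a_1}=(2,0),\qquad v_{b_1}=(0,1),\qquad v_{a_2}=(0,\varepsilon),\qquad v_{b_2}=(1,0).$$
Greedy selection by volume takes $a_1$ and then $a_2$, for a determinant of $4\varepsilon^2$. Each feasible single swap produces two parallel vectors, so this basis is also a local optimum. The basis $\{b_1,b_2\}$ has determinant 1. The ratio $1/(4\varepsilon^2)$ is unbounded as $\varepsilon\to0$.
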